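\documentclass[sigconf,nonacm]{acmart}
\usepackage{amsmath}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\Dir}{\operatorname{Dir}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\setcopyright{none}

\title{Omission Is Not Enough: A Barrier for Universally Truthful Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A platform that composes its pages with a generative model has two levers: the requests it sends to the model, and the freedom to omit ads afterwards. Do these suffice to turn any good allocation algorithm into a truthful auction? Hartline and Lucier asked in 2010 whether single-parameter approximation algorithms can be made ex post truthful at a constant-factor loss. Earlier impossibility results forbid omission or impose requirements beyond truthfulness and approximation. We show that the answer is no for universal truthfulness, even when omission is allowed. With $n$ bidders, every black-box transformation that makes polynomially many queries loses a factor $\Omega((\log n/\log\log n)^{1/3})$, both in worst-case approximation ratio and in expected welfare under a known product prior. A loss of $O(\log n)$ is achievable for polynomially bounded values, so the optimal loss is $\log^{\Theta(1)}n$. For expected welfare, the loss stays unbounded when service is binary.

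The hard instance is a position auction whose renderer drops ads pseudorandomly. Thinning makes it truthful in expectation with the algorithm's full guarantee, so it also separates the two standard notions of truthfulness in a single-parameter setting. Our key step is a coordination lemma. If the renderings chosen at neighboring bid profiles kept the same bidders, then each rendering could be decoded from distant profiles, although those profiles know too little to request it.
\end{abstract}

\maketitle

\section{Introduction}

Suppose a platform asks a language model to write a travel guide that mentions a ranked list of sponsors. The model includes some sponsors and skips others, and a small change to the request can change which ones appear. The platform may retry, and it may delete a sponsor from the finished page. It cannot insert one. Its allocation procedure is therefore a black box in a \emph{downward-closed} environment: any outcome that the box produces can be reduced, but not improved.

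Truthfulness requires that a higher bid never lower a bidder's service, and omission is a powerful way to enforce this. Liu et al.~\cite{liu} and Jiang et al.~\cite{jiang} omit ads at random to obtain truthful factor-two mechanisms for the cascade auctions of Balseiro et al.~\cite{balseiro}. These mechanisms are \emph{truthful in expectation}: honesty is optimal on average over the platform's coins. A \emph{universally truthful} mechanism makes honesty optimal for every outcome of those coins. It thus includes deterministic auctions, and it stays truthful if the coins are published.

We ask whether omission can deliver this stronger guarantee in general. Hartline and Lucier~\cite{hl} asked whether every $f(n)$-approximation algorithm for a single-parameter problem can be converted into an ex post truthful $\Theta(f(n))$-approximation, in either the worst-case or the Bayesian sense. Chawla, Immorlica, and Lucier~\cite{cil} ruled out worst-case black-box conversions, but their construction depends on the inability to omit bidders. The downward-closed case, which contains sponsored search and knapsack auctions, was singled out as open~\cite{roughgarden,suksompong}. For expected welfare, Gergatsouli, Lucier, and Tzamos~\cite{glt} conjectured that no dominant-strategy reduction exists, and proved this for maximal-in-distributional-range mechanisms.

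We settle both questions for universal truthfulness. Every transformation with polynomially many queries loses a factor $\Omega((\log n/\log\log n)^{1/3})$ in some downward-closed environment (Theorem~\ref{thm:loss}). The transformation may be randomized and adaptive, may know the prior, and may compute without limit between queries. Our bounds do not apply to truthfulness in expectation. Indeed, on our instances that notion is easy to achieve.

Our key idea is to show that \emph{survival cannot be coordinated}. To earn high welfare, a mechanism must request better slots for higher bids. To be monotone, it must then arrange that a bidder who survived the old request also survives the new one. One such coincidence is easy to arrange by retrying. The difficulty is that every profile has many neighbors, and each neighbor may inspect the others' requests before choosing its own. We prove that no scheme of mutual inspection produces enough coincidences.

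\subsection{Contributions and Techniques}

\textbf{A separation in position auctions (Section~\ref{sec:instance}).} We attach a random renderer to a position auction. A simple algorithm has a welfare guarantee at every profile, and thinning matches that guarantee truthfully in expectation (Proposition~\ref{prop:positive}). Universally truthful mechanisms fall short by an unbounded factor, even if they query the renderer directly (Theorem~\ref{thm:barrier}).

\textbf{The coordination lemma (Section~\ref{sec:coord}).} We consider adaptive query procedures placed on two adjacent layers of the Boolean cube. If their selected answers agree along many edges, list decoding recovers the answer selected at one vertex from those selected far away. A fresh random answer cannot be predicted, so the distant vertices must have made the same query. A reversible-walk argument shows that they cannot have guessed it (Lemma~\ref{lem:coord}).

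\textbf{The cost of universal truthfulness (Section~\ref{sec:cost}).} Comparing each bid with the highest possible bid reduces the welfare bound to this lemma. A random threshold loses only $O(\log n)$ for polynomially bounded values (Proposition~\ref{prop:upper}), so our lower bound is tight up to the exponent of the logarithm.

\subsection{Related Work}

\paragraph{Black-box reductions.}
Nearly lossless reductions exist for Bayesian incentive compatibility~\cite{hl,hkm,bh,dhkn}. For truthfulness in expectation, they exist for packing problems with an FPTAS~\cite{dr} and for symmetric single-parameter problems~\cite{hwz}. Babaioff, Lavi, and Pavlov~\cite{blp} give a reduction whose loss is logarithmic in the range of values. Proposition~\ref{prop:upper} is a standard variant of that bound, with the resampling idea of~\cite{hl}.

\paragraph{Impossibility results.}
The polynomial lower bound of~\cite{cil} covers truthfulness in expectation, and Pass and Seth~\cite{ps} extend it under cryptographic assumptions. Both use feasibility constraints that are not downward-closed. The downward-closed bounds of Suksompong~\cite{suksompong} require preserving welfare at every single profile, or confine queries to a small Hamming ball. The single-parameter bound of~\cite{glt} assumes that the mechanism maximizes over its own range. We make none of these assumptions. Dobzinski and Dughmi~\cite{dd} separate the two notions of truthfulness in a multi-parameter setting. We know of no earlier unbounded separation for single-parameter downward-closed problems.

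\paragraph{Techniques.}
The thinning in Proposition~\ref{prop:positive} follows the principle of~\cite{liu,jiang}: omit ads so that expected service takes a form that is easy to optimize. Our list-size estimate is the Johnson bound from coding theory~\cite{johnson}. Playing the rigidity of solutions against the locality of an algorithm is in the spirit of the overlap-gap method~\cite{gs}.

\section{Model}\label{sec:model}

There are $n$ advertisers. An outcome is a service vector $x$ from a feasible set $\mathcal F$. Service is \emph{divisible} if $\mathcal F\subseteq[0,1]^n$, as with click-through rates, and \emph{binary} if $\mathcal F\subseteq\{0,1\}^n$. In both cases $\mathcal F$ is downward-closed: lowering coordinates preserves feasibility. Advertiser $i$ has a private value $v_i\ge0$ per unit of service and quasilinear utility. Welfare is $v\cdot x$, and $\OPT(v)$ is its maximum over $\mathcal F$.

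A mechanism is \emph{universally truthful} if it is a distribution over deterministic truthful mechanisms. The allocation of a deterministic truthful mechanism is \emph{monotone}: $x_i(v)$ is nondecreasing in $v_i$ for every $v_{-i}$~\cite{myerson}. Our lower bounds use no other consequence of truthfulness.

\paragraph{Timing and information.}
As in~\cite{cil,glt}, a \emph{transformation} receives the bids, the prior if there is one, and oracle access to an algorithm $A$ that maps value vectors to $\mathcal F$. It does not see $\mathcal F$. It makes adaptive queries at arbitrary nonnegative vectors. It then returns zero or a vector dominated by one of the answers, since these are the only outcomes it knows to be feasible. It is universally truthful if the resulting mechanism is so for every $A$.

The \emph{approximation ratio} of a rule is the infimum, over profiles $v\ne0$, of its expected welfare divided by $\OPT(v)$. The \emph{worst-case loss} of a transformation on $A$ is the ratio of $A$ divided by that of the mechanism. The \emph{Bayesian loss} is the corresponding quotient of expected welfares under the prior.

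\noindent\textit{Running example (Two seeds).} Advertisers $1$ and $2$ compete for slots of quality $1$ and $1/2$. A request consists of a ranking and a seed, and the renderer keeps only the advertiser shown below.
\[
\begin{array}{c|cc}
\text{ranking}&\text{seed }a&\text{seed }b\\\hline
(1,2)&1&2\\
(2,1)&2&1
\end{array}
\]
Ranking by bid with a uniform seed gives expected service $1/2$ in the first slot and $1/4$ in the second, which is monotone. With seed $b$ fixed, however, advertiser $1$ receives $1/2$ when outbid and nothing when bidding higher. The platform can repair this by coordinating seeds. On heads it uses $a$ for $(1,2)$ and $b$ for $(2,1)$, and on tails it does the reverse. Section~\ref{sec:coord} shows that such repairs fail when there are many advertisers.

\section{Rendered Position Auctions}\label{sec:instance}

We first describe a random family of environments, and then compare what the two notions of truthfulness achieve on it.

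\subsection{The Construction}

Fix integers $\kappa\ge1$ and $L\ge8$. Put $\rho=1$ for divisible service and $\rho=2^L$ for binary service, and let
\begin{equation}\label{eq:params}
\begin{aligned}
T&=768\,\kappa\rho L^2,& p&=T^{-15T},\\
n&\ge T^{200LT},& b&=\lfloor n^{1/(2L)}\rfloor.
\end{aligned}
\end{equation}
These choices give
\begin{equation}\label{eq:facts}
\frac4b\le p^5,\qquad b^L\le\sqrt n,\qquad \max\{2^L,T\}\le\frac1p\le n^{1/80}.
\end{equation}

For $\ell=1,\ldots,L$ there are $\lfloor nb^{-\ell}\rfloor$ slots of \emph{class} $\ell$, each of quality $a_\ell=2^{\ell-L}$. A \emph{plan} $\lambda\in\{0,\ldots,L\}^n$ assigns advertisers to classes within these capacities. Class $0$ means unplaced, and $a_0=0$. A \emph{request} $w=(\lambda,s)$ consists of a plan and a seed $s\in\{1,\ldots,2^{n^2}\}$.

The \emph{renderer} is drawn once and then fixed. Independently for each request $w$, it has a set $H(w)$ of \emph{survivors}, which contains each advertiser independently with probability $p$. An advertiser outside $H(w)$ has service $\sigma_i(w)=0$. A survivor has $\sigma_i(w)=a_{\lambda_i}$ in the divisible model. In the binary model, a survivor's service is an independent bit of mean $a_{\lambda_i}$. Either way, $\E\sigma_i(w)=pa_{\lambda_i}$.

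The feasible set is the downward closure of the vectors $\sigma(w)$. A mechanism with \emph{renderer access} adaptively queries requests $w$, learning $H(w)$ and $\sigma(w)$. It then selects one of the queried requests and outputs some $x\le\sigma(w)$.

Under the prior, each advertiser independently has \emph{level} $\ell\in\{1,\ldots,L\}$ with probability $b^{-\ell}$, and then has value $b^\ell/a_\ell$. With the remaining probability its value is zero. Nonzero values increase with the level and lie in $[1,n]$.

Let $W(v)=\max_\lambda\sum_iv_ia_{\lambda_i}$, which is attained by sorting the bids. The number of advertisers at level $\ell$ is binomial with mean $nb^{-\ell}\ge\sqrt n$. Placing them in class $\ell$, up to capacity, yields expected value at least $n/2$. Hence
\begin{equation}\label{eq:benchmark}
\E\,W(v)\ge nL/2.
\end{equation}

\subsection{Approximation and Thinning}

Call a renderer \emph{balanced} if every plan $\lambda$ has two properties. First, for each $i$, the average $m_i(\lambda)$ of $\sigma_i(\lambda,s)$ over $s\le n^2$ is at least $pa_{\lambda_i}/2$. Second, some seed makes every advertiser a survivor.

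\begin{proposition}[Balanced renderers]\label{prop:positive}
The renderer is balanced with probability at least $2/3$. For a balanced renderer, a deterministic algorithm $A$ and a mechanism that is truthful in expectation each obtain welfare at least $pW(v)/2$ at every $v$, using $n^2$ requests. For divisible service, $\OPT(v)=W(v)$, so both have approximation ratio at least $p/2$.
\end{proposition}
\begin{proof}
There are at most $(L+1)^n$ plans. Since $pa_\ell\ge p^2$ for $\ell\ge1$, a Chernoff bound shows that a given plan and advertiser violate the first property with probability at most $\exp(-n^2p^2/8)$. A given plan violates the second with probability at most $\exp(-2^{n^2}p^n)$. By~\eqref{eq:facts}, a union bound proves the first claim.

Let $\lambda$ attain $W(v)$. The algorithm $A$ queries the first $n^2$ seeds with this plan and returns the outcome of highest welfare. That welfare is at least the average $\sum_iv_im_i(\lambda)\ge pW(v)/2$.

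The mechanism instead draws one of these seeds uniformly and retains each placed advertiser $i$ with probability $pa_{\lambda_i}/(2m_i(\lambda))$. Expected service is then exactly $pa_{\lambda_i}/2$. This is the welfare-maximizing allocation of an ordinary position auction with qualities $pa_\ell/2$, so VCG payments make it truthful in expectation.

For divisible service, no outcome exceeds $W(v)$, and the second property provides an outcome that attains it.
\end{proof}

\subsection{The Barrier}

By~\eqref{eq:benchmark}, both rules of Proposition~\ref{prop:positive} have expected welfare at least $pnL/4$. Universal truthfulness loses the factor $L$.

\begin{theorem}[Barrier with renderer access]\label{thm:barrier}
Consider either service model with parameters~\eqref{eq:params}. For every mechanism that queries at most $n^\kappa$ requests, there is a balanced renderer under which the mechanism either is not universally truthful or has expected welfare at most $27pn$.
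\end{theorem}

We prove this in Section~\ref{sec:cost}. Since access to $A$ can be simulated with renderer access, the black-box bounds follow.

\begin{theorem}[Loss of black-box transformations]\label{thm:loss}
Let $n$ be sufficiently large and let $1\le\kappa_0\le\sqrt{\log n}$ be an integer. Every universally truthful transformation with at most $n^{\kappa_0}$ queries has the following losses on some algorithm in a downward-closed environment, with independent values in $\{0\}\cup[1,n]$.
\begin{enumerate}
\item For divisible service, both the worst-case loss and the Bayesian loss are
\[
\Omega\Bigl(\bigl(\tfrac{\log n}{\kappa_0\log\log n}\bigr)^{1/3}\Bigr).
\]
\item For binary service, the Bayesian loss is $\Omega(\log\log n)$.
\end{enumerate}
For fixed $\kappa_0$ and divisible service, both losses exceed any given constant already on some constant-factor approximation algorithm.
\end{theorem}
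\begin{proof}
Put $\kappa=\kappa_0+3$ and apply the transformation to the algorithm $A$ of Proposition~\ref{prop:positive}. The result is a universally truthful mechanism with at most $n^\kappa$ requests. For some balanced renderer its expected welfare is at most $27pn$, so its Bayesian loss is at least $L/108$.

By~\eqref{eq:benchmark}, there is also a profile $v\ne0$ at which its expected welfare is at most $54pW(v)/L$. For divisible service, $W(v)=\OPT(v)$ and $A$ has ratio at least $p/2$. The worst-case loss is therefore at least $L/108$ as well.

It remains to choose $L$ subject to $200LT\log T\le\log n$. For $\rho=1$, a sufficiently small constant times $(\log n/(\kappa\log\log n))^{1/3}$ is admissible. For $\rho=2^L$, take $L=\lfloor\frac14\log_2\log_2n\rfloor$. If instead $L$ and $\kappa$ are constants, then so is $p$, which gives the last claim.
\end{proof}

\section{Survival Cannot Be Coordinated}\label{sec:coord}

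This section isolates the combinatorial core of the proof. Let $N$ be a set of at most $n$ elements, where $n\ge3$. Let $k\ge1$ satisfy $d:=|N|-k+1\ge k$. The \emph{upper} vertices are the $k$-subsets of $N$, and the \emph{lower} vertices are the $(k-1)$-subsets. Edges are given by inclusion.

The set of \emph{directions} at a vertex $X$ is $\Dir(X)=X$ if $X$ is upper and $\Dir(X)=N\setminus X$ if $X$ is lower. Write $X^i$ for the neighbor in direction $i$, and $\deg X=|\Dir(X)|\in\{k,d\}$.

Each possible query $w$ has a fixed \emph{marked set} $G(w)\subseteq N$ with $|G(w)|\le\eta d$. Its answer is a random set $H(w)\subseteq N$. Every element belongs to every answer independently with probability $p$. Each vertex $X$ has a deterministic adaptive procedure, its \emph{run}, which makes at most $q$ queries and selects one of them, $F(X)$. The edge from an upper vertex $X$ in direction $i$ is \emph{good} if
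\[
i\in G(F(X))\cap H(F(X))\cap H(F(X^i)).
\]

In the application, upper vertices are the possible sets of highest bidders, and marked elements are those placed in high slots. Independent selections would make at most about a $p^2$ fraction of edges good, and perfect coordination would make about a $p$ fraction good.

\begin{lemma}[Coordination lemma]\label{lem:coord}
Let $r$ and $1/c$ be positive integers, and put $T=64r/c$. Suppose that
\[
p\le T^{-15T},\qquad \eta\le p^5,\qquad q\le\eta^{-r/4},\qquad k\ge\eta^{-4}\ln n.
\]
Then the expected fraction of good edges is at most $cp$.
\end{lemma}

Throughout the proof, put
\[
\gamma=c/4=16r/T,\qquad \theta=T^{-3},\qquad R=2T.
\]
The runs within distance $R$ of a vertex make at most $Q=2qn^R$ queries in total.

\subsection{Decoding without a Given Query}

We define lists that try to recover $F(X)$ from the selections at distance $j$, without ever making a forbidden query $u$.

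Stop each run just before it first asks $u$, if it ever does. Let $P^u_j(X)$ be the set of queries asked by the stopped runs within distance $j$ of $X$. In particular, $u\notin P^u_j(X)$. Let $\Lambda^u_0(X)=\{F(X)\}$ if the run at $X$ never asks $u$, and let $\Lambda_0^u(X)=\varnothing$ otherwise. For $0\le j<R$, define
\begin{align*}
D^u_j(X)&=\{i\in\Dir(X): i\in H(w)\text{ for some }w\in\Lambda^u_j(X^i)\},\\
\Lambda^u_{j+1}(X)&=\{w\in P^u_{j+1}(X):|H(w)\cap D^u_j(X)|\ge\theta p\deg X\}.
\end{align*}
Thus $D^u_j(X)$ predicts the survivors at $X$ from the neighbors' lists, and $\Lambda^u_{j+1}(X)$ collects the known queries that fit this prediction.

We drop the superscript when no query is forbidden. Two facts follow by induction on $j$. The set $D^u_j(X)$ is determined by the stopped runs within distance $j+1$ of $X$. Also, forbidding a query only shrinks the sets: $\Lambda^u_j(X)\subseteq\Lambda_j(X)$ and $D^u_j(X)\subseteq D_j(X)$.

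Call $X$ \emph{typical} if the following three conditions hold.
\begin{enumerate}
\item[(a)] Every $w\in P_R(X)$ has $|H(w)\cap\Dir(X)|\le2p\deg X$, and all distinct $w,w'\in P_R(X)$ have
\[
|H(w)\cap H(w')\cap\Dir(X)|\le2p^2\deg X.
\]
\item[(b)] All distinct $w,w'\in P_R(X)$ satisfy
\[
\sum_{i\in X\cap G(w)\cap G(w')}(\one[i\in H(w)]-p)(\one[i\in H(w')]-p)\le\eta k.
\]
\item[(c)] For every query $u$ and every $j<R$, if $F(X)\notin P^u_{j+1}(X)$, then
\[
|H(F(X))\cap D^u_j(X)|\le p|D^u_j(X)|+\eta\deg X.
\]
\end{enumerate}

\begin{lemma}[Fresh answers]\label{lem:typical}
Each vertex is typical with probability at least $1-p^2$.
\end{lemma}
\begin{proof}
Suppose a process asks a new query $w$ after fixing a vector $z\in[-1,1]^N$ with at most $m$ nonzero entries, where $m\ge k$. The answer is independent of the past. By Hoeffding's inequality,
\begin{equation}\label{eq:fresh}
\Pr\Bigl[\sum_iz_i(\one[i\in H(w)]-p)>\eta m\Bigr]\le e^{-2\eta^2k}.
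\end{equation}

Execute the runs within distance $R$ of $X$ in a fixed order. For~(a), apply~\eqref{eq:fresh} to each new query with $m=\deg X$. Take $z$ to be the indicator of $\Dir(X)$, and also of $H(w')\cap\Dir(X)$ for each earlier $w'$. The stated bounds follow because $p(p+\eta)+\eta\le2p^2$. For~(b), take $m=k$ and let $w$ be the later of the two queries. Its coefficients in the sum are known before its answer is revealed.

For~(c), fix $j$ and execute the runs within distance $j+1$ in a fixed order. If none asks $u$, then $F(X)\in P^u_{j+1}(X)$ and there is nothing to prove. Otherwise $u$ is the $t$-th distinct query for some $t\le Q$. For each fixed $t$, consider the process that forbids the $t$-th distinct query at the moment it is first proposed. This process executes exactly the stopped runs for $u$, so it determines $D^u_j(X)$. Now let it finish the run at $X$. If $F(X)\notin P^u_{j+1}(X)$, then $F(X)$ is one of at most $q$ new queries in this continuation. Apply~\eqref{eq:fresh} to each of them, with $z$ the indicator of $D^u_j(X)$.

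We have applied~\eqref{eq:fresh} at most $Q+2Q^2+RQq\le2RQ^2$ times. The hypotheses of Lemma~\ref{lem:coord} give
\[
\ln(2RQ^2/p^2)\le8T\eta^{-1}\ln n\le2\eta^{-2}\ln n\le2\eta^2k,
\]
so the total failure probability is at most $p^2$.
\end{proof}

Condition~(c) is useful only when the predicted set is small. Put $\beta_j(X)=|D_j(X)|/\deg X$. Call $X$ \emph{regular} if it is typical and $\beta_j(X)\le\theta/2$ for all $j<R$.

\begin{lemma}[Predictions are sparse]\label{lem:sparse}
The expected fraction of edges that are good and have an irregular endpoint is at most $cp/2$.
\end{lemma}
\begin{proof}
Let $X$ be typical, and write $M=|\Lambda_{j+1}(X)|$ and $\beta=\beta_j(X)$. For $i\in D_j(X)$, let $t_i$ count the members $w$ of $\Lambda_{j+1}(X)$ with $i\in H(w)$. The definition of the list and condition~(a) give
\[
\sum_it_i\ge M\theta p\deg X,\qquad \sum_it_i^2\le(2Mp+2M^2p^2)\deg X.
\]
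By Cauchy--Schwarz, $Mp\theta^2\le2\beta+2\beta Mp$. If $\beta\le\theta^2/4$, this yields $Mp\le4\beta/\theta^2$. By~(a), the answers to the queries in $\Lambda_{j+1}(X)$ then cover at most an $8\beta/\theta^2$ fraction of $\Dir(X)$. The same conclusion is trivial if $\beta>\theta^2/4$.

Let $\mu_j$ be the larger of the two expectations of $\beta_j$, for a uniform upper vertex and for a uniform lower vertex. A uniform edge is obtained by choosing a uniform vertex on either side and then a uniform direction. Hence the expectation of $\beta_j$ on one side equals the expected fraction of $\Dir(X)$ covered by the answers in $\Lambda_j(X)$, for $X$ uniform on the other side. With Lemma~\ref{lem:typical}, we obtain
\[
\mu_0\le2p+p^2,\qquad \mu_{j+1}\le8\mu_j/\theta^2+p^2.
\]
Thus $\mu_j\le3p(9/\theta^2)^j$. By Markov's inequality, a uniform vertex on either side has $\beta_j>\theta/2$ for some $j<R$ with probability at most
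\[
\frac2\theta\sum_{j<R}\mu_j\le2p(9T^6)^{2T}\le2T^{-T}\le\frac c{16}.
\]
At a typical vertex, at most a $2p$ fraction of the edges are good, by~(a). Summing over the two sides bounds the required fraction by $2(p^2+2pc/16)\le cp/2$.
\end{proof}

\subsection{Distant Vertices Must Make the Same Query}

Fix all answers. A \emph{core} is a nonempty subgraph whose edges are good, whose vertices are regular, and in which every vertex $X$ has at least $\gamma p\deg X$ edges. The \emph{core walk} repeatedly follows a uniformly random core edge. We will show that no core exists.

\begin{lemma}[Propagation]\label{lem:propagate}
Start the core walk at any vertex $X_0$ of a core. With probability at least $1-\gamma/16$, the run at the vertex reached after $R$ steps asks $F(X_0)$.
\end{lemma}
\begin{proof}
Put $u=F(X_0)$. Let $\psi_j(X)$ be the probability that $j$ steps from $X$ end at a vertex whose run never asks $u$. We claim that, for every core vertex $X$ and every $j\le R$,
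\begin{equation}\label{eq:induct}
F(X)\notin\Lambda^u_j(X)\quad\Longrightarrow\quad\psi_j(X)\le j\theta/\gamma.
\end{equation}
For $j=0$, the hypothesis says that the run at $X$ asks $u$, so $\psi_0(X)=0$.

Suppose that $F(X)\notin\Lambda^u_{j+1}(X)$. Then
\[
|H(F(X))\cap D^u_j(X)|<\theta p\deg X.
\]
If $F(X)\in P^u_{j+1}(X)$, this is the definition of the list. Otherwise it follows from~(c), because $|D^u_j(X)|\le(\theta/2)\deg X$ and $\eta<\theta p/2$.

Consider a core neighbor $X^i$ with $F(X^i)\in\Lambda^u_j(X^i)$. The edge is good, so $i$ lies in both $H(F(X))$ and $D^u_j(X)$. Such neighbors therefore form at most a $\theta/\gamma$ fraction of the core neighbors of $X$. The induction hypothesis applies to all the others, which proves~\eqref{eq:induct}.

Finally, $F(X_0)=u$ is not in $\Lambda^u_R(X_0)$, since it is not in $P^u_R(X_0)$. Hence $\psi_R(X_0)\le2/(\gamma T^2)\le\gamma/16$, using $\gamma\ge16/T$.
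\end{proof}

\subsection{Distant Vertices Cannot Guess the Query}

Draw an upper core vertex $X_0$ with probability proportional to its core degree, and run the core walk
\[
X_0,\ Y_1,\ X_1,\ \ldots,\ Y_T,\ X_T.
\]
The sequence is reversible: it has the same law when read backwards. Let $i_t$ be the element removed in the step from $X_{t-1}$ to $Y_t$, and put
\[
Z=|\{t\le T:i_t\in G(F(X_0))\}|.
\]
By goodness, $i_t$ is marked by $F(X_{t-1})$. The marked set may change at every step, but the next lemma shows that $i_t$ is often marked by $F(X_0)$ too.

\begin{lemma}[Marks persist]\label{lem:persist}
$\E Z\ge4r$.
\end{lemma}
\begin{proof}
For an upper core vertex $X$, define three vectors in $\mathbb R^N$. Let $f(X)$ be the indicator of $X\cap G(F(X))$. Let $h(X)$ be the uniform distribution on the core directions at $X$, whose entries are at most $1/(\gamma pk)$. Let
\[
e(X)_i=f(X)_i\bigl(\one[i\in H(F(X))]-p\bigr).
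\]
Core directions are marked survivors, so $\gamma pk\,h(X)\le pf(X)+e(X)$ coordinatewise. For $1\le t<T$, it follows that
\begin{equation}\label{eq:split}
\begin{aligned}
\Pr[i_{t+1}\in G(F(X_0))]&\ge\E\langle f(X_0),h(X_t)\rangle\\
&\ge\gamma k\,\E\langle h(X_0),h(X_t)\rangle\\
&\qquad-p^{-1}\E\langle e(X_0),h(X_t)\rangle.
\end{aligned}
\end{equation}

For the first term, condition on the vertex $V$ halfway between $X_0$ and $X_t$. By reversibility, $X_0$ and $X_t$ are then independent and identically distributed. Thus $\E\langle h(X_0),h(X_t)\rangle=\E\|g(V)\|_2^2$, where $g(V)=\E[h(X_t)\mid V]$. The set $X_t$ has at most $t$ elements outside $V$. The probability vector $g(V)$ therefore puts mass at least $1-t/(\gamma pk)\ge3/4$ on $V$. Since $|V|\le k$, we have $\|g(V)\|_2^2\ge1/(2k)$. The first term of~\eqref{eq:split} is at least $\gamma/2$.

For the second term, condition on $Y_1=Y$. Then $X_0$ is a uniform core neighbor of $Y$ and is independent of $X_t$. Let $X,X'$ be two independent uniform core neighbors of $Y$. If $F(X')=F(X)$, then the element added to form $X'$ lies in $G(F(X))$. This has probability at most $\eta d/(\gamma pd)$, and in this case $\langle e(X),e(X')\rangle\le k$. Otherwise $X\cap X'=Y$, and condition~(b) at $Y$ gives $\langle e(X),e(X')\rangle\le\eta k$. Hence
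\[
\bigl\|\E[e(X_0)\mid Y_1]\bigr\|_2^2\le\frac{2\eta k}{\gamma p},\qquad
\bigl\|\E[h(X_t)\mid Y_1]\bigr\|_2^2\le\frac1{\gamma pk}.
\]
By Cauchy--Schwarz, the subtracted term in~\eqref{eq:split} is at most $\sqrt{2\eta}/(\gamma p^2)$. This is at most $\gamma/4$, since $\eta\le p^5\le\gamma^4p^4/32$.

So each of $i_2,\ldots,i_T$ lies in $G(F(X_0))$ with probability at least $\gamma/4$, and $i_1$ always does. Therefore $\E Z\ge\gamma T/4=4r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coord}]
Fix the answers and suppose that a core exists. Condition on $X_T$ and read the walk backwards. The elements $i_T,\ldots,i_1$ are now \emph{added}, and each is uniform among at least $\gamma pd$ options given the past. For a fixed query $w$, each therefore lies in $G(w)$ with conditional probability at most $\eta/(\gamma p)$. The probability that some query of the run at $X_T$ marks $i_t$ for $r$ different indices $t$ is at most
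\[
q\binom Tr\Bigl(\frac{\eta}{\gamma p}\Bigr)^r\le q\,\eta^{r/2}\le\eta^{r/4}\le\frac\gamma{16}.
\]
By Lemma~\ref{lem:propagate}, that run asks $F(X_0)$ except with probability $\gamma/16$. So $Z<r$ with probability at least $1-\gamma/8$, and $\E Z\le r+\gamma T/8=3r$. This contradicts Lemma~\ref{lem:persist}. Hence no core exists.

Now start with the good edges between regular vertices, and repeatedly delete a vertex $X$ that has fewer than $\gamma p\deg X$ remaining edges. Since there is no core, this deletes every edge. The deletions on each side account for at most a $\gamma p$ fraction of all edges. Thus good edges between regular vertices form at most a $2\gamma p=cp/2$ fraction, for every choice of the answers. Adding the bound of Lemma~\ref{lem:sparse} completes the proof.
\end{proof}

\section{The Cost of Universal Truthfulness}\label{sec:cost}

\subsection{From Coordination to Welfare}

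Monotonicity bounds an advertiser's service at every level by its service at level $L$. If the advertiser holds a low slot at level $L$, only a few levels can contribute much welfare. If it holds a high slot, then serving it at a lower level creates a good edge.

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Fix the mechanism's coins. At profile $v$ it selects a request $F(v)$ and outputs $x(v)\le\sigma(F(v))$. Let $\chi$ be the indicator, a function of the renderer, that $x$ is monotone on the support of the prior. We show that
\begin{equation}\label{eq:goal}
\E[\chi\;v\cdot x(v)]\le9pn,
\end{equation}
where the expectation is over the renderer and the prior.

Draw a uniform advertiser $i$, and draw $v_{-i}$ from the prior. Let $v^\ell$ be the profile in which $i$ has level $\ell$. Level $\ell$ has probability $b^{-\ell}$ and value $b^\ell/a_\ell$, so
\[
\E[\chi\;v\cdot x(v)]=n\sum_{\ell=1}^L\E\bigl[\chi\,x_i(v^\ell)/a_\ell\bigr].
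\]
Let $\tau_\ell$ be the class of $i$ in the request $F(v^\ell)$. Let $\mathcal E_\ell$ be the event that $\tau_L>\ell$ and $i\in H(F(v^\ell))\cap H(F(v^L))$. We claim that
\begin{equation}\label{eq:three}
\begin{aligned}
\chi\,\frac{x_i(v^\ell)}{a_\ell}\le{}&2^L\one[\tau_\ell>\ell]\\
&+\one[1\le\tau_L\le\ell]\,\frac{\sigma_i(F(v^L))}{a_\ell}+\rho\,\one[\mathcal E_\ell].
\end{aligned}
\end{equation}
The first term covers the case $\tau_\ell>\ell$. In the remaining case, we may assume that $\chi=1$ and $x_i(v^\ell)>0$. Monotonicity gives $\sigma_i(F(v^L))\ge x_i(v^\ell)>0$. If $\tau_L\le\ell$, the second term suffices. If $\tau_L>\ell$, then $\mathcal E_\ell$ occurs, and $x_i(v^\ell)/a_\ell\le\rho$ in both service models because $\tau_\ell\le\ell$. We now sum each term over $\ell$.

\emph{Slots above the level.} At most $2nb^{-\ell-1}$ advertisers occupy classes above $\ell$ in any plan. Hence $\Pr[\tau_\ell>\ell]\le b^\ell\cdot2b^{-\ell-1}=2/b$. By~\eqref{eq:facts}, the first terms contribute at most $L2^{L+1}/b\le p$.

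\emph{Low slots at the top level.} For a request $w=(\lambda,s)$, put $\xi_j(w)=\sigma_j(w)/a_{\lambda_j}$, with $\xi_j(w)=0$ if $j$ is unplaced. Since $\sum_{\ell\ge\tau}1/a_\ell\le2/a_\tau$, the second terms sum to at most $2\xi_i(F(v^L))$.

Fix a profile, and let $S$ be its set of level-$L$ advertisers. For a new request $w$, the variables $\xi_j(w)$ are independent, lie in $[0,2^L]$, and have mean at most $p$. Using $e^t\le1+2t$ on $[0,1]$, we get
\[
\E\exp\Bigl(2^{-L}\sum_{j\in S}\xi_j(w)\Bigr)\le\exp(2^{1-L}p|S|).
\]
Summing over the at most $n^\kappa$ queried requests and applying Jensen's inequality gives
\[
\E\sum_{j\in S}\xi_j(F(v))\le2p|S|+2^L\kappa\ln n.
\]
Now average over the prior, under which $\E|S|=nb^{-L}$, and multiply by $b^L/n$. By~\eqref{eq:facts},
\[
\E\,\xi_i(F(v^L))\le2p+b^L2^L\kappa(\ln n)/n\le3p.
\]
The second terms therefore contribute at most $6p$.

\emph{High slots at the top level.} The event $\mathcal E_L$ is empty, so fix $\ell<L$. Let $X$ be the set of level-$L$ advertisers in $v^L$, and let $N$ be the set of those with level $\ell$ or $L$. Condition on $N$, on $k=|X|$, and on the levels outside $N$. By symmetry, $(X,i)$ is then a uniform edge of the graph of Section~\ref{sec:coord}. A vertex corresponds to the profile in which its elements have level $L$ and the rest of $N$ has level $\ell$.

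Condition also on all coins of the renderer except the sets $H(w)\cap N$. The mechanism is then a deterministic run at each vertex. Let $G(w)$ be the set of advertisers in $N$ whom $w$ places above class $\ell$. With this marking, $\mathcal E_\ell$ is exactly the event that the edge is good.

By Chernoff bounds, except with probability $3e^{-\sqrt n/20}$,
\[
\tfrac12nb^{-L}\le k\le2nb^{-L}\quad\text{and}\quad d\ge\tfrac12nb^{-\ell}.
\]
In that case $d\ge k\ge\sqrt n/2$, and $|G(w)|\le\eta d$ for $\eta=4/b$. Take $c=1/(\rho L)$, $r=12\kappa L$, and $q=n^\kappa$, so that $64r/c$ is the $T$ of~\eqref{eq:params}. The hypotheses of Lemma~\ref{lem:coord} hold:
\begin{itemize}
\item $\eta\le p^5$, by~\eqref{eq:facts};
\item $\eta^{-r/4}=(b/4)^{3\kappa L}\ge n^\kappa$, since $b/4\ge n^{1/(3L)}$;
\item $\eta^{-4}\ln n\le n^{1/4}(\ln n)/256\le k$, since $L\ge8$.
\end{itemize}
Hence $\Pr[\mathcal E_\ell]\le cp+3e^{-\sqrt n/20}\le2cp$. The third terms contribute at most $2\rho Lcp=2p$.

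The three contributions add up to~\eqref{eq:goal}. Average~\eqref{eq:goal} over the mechanism's coins. By Markov's inequality, with probability at least $2/3$ over the renderer, the expectation of $\chi\;v\cdot x(v)$ over the coins and the prior is at most $27pn$. By Proposition~\ref{prop:positive}, some such renderer is balanced. If the mechanism is universally truthful for it, then $\chi=1$ almost surely, and the expected welfare is at most $27pn$.
\end{proof}

\subsection{A Logarithmic Upper Bound}

The barrier arises because the request depends on how high a bid is. A mechanism that learns only one bit from each advertiser avoids it, at a logarithmic price.

\begin{proposition}[Random threshold]\label{prop:upper}
Let values lie in $\{0\}\cup[1,V]$, and put $J=\lfloor\log_2V\rfloor+1$. In every downward-closed environment, there is a universally truthful transformation with one query and worst-case loss at most $2J$. For independent values, there is one with Bayesian loss at most $2J$.
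\end{proposition}
\begin{proof}
Draw $t$ uniformly from $\{1,2,\ldots,2^{J-1}\}$, and let $S$ be the set of advertisers bidding at least $t$. Query $A$ at a vector that depends on the bids only through $S$. Omit everyone outside $S$, and charge $t$ per unit of service. For fixed coins, an advertiser only decides whether to accept the price $t$, so the mechanism is truthful. Its welfare is at least its revenue. For every value $v_i$, the thresholds not exceeding $v_i$ sum to at least $v_i/2$.

For the worst case, query $A$ at $t\one_S$. If $A$ has ratio $\alpha$ and $x^*$ is optimal for $v$, the expected revenue is at least $\alpha\,\E[t\sum_{i\in S}x^*_i]\ge\alpha\OPT(v)/(2J)$.

For the Bayesian case, redraw each bid from its prior conditioned on its side of $t$, using a fixed value if that side has probability zero. The redrawn profile $v'$ follows the prior, independently of $t$. The expected revenue is $\E[t\sum_{i:v'_i\ge t}A_i(v')]\ge\E[v'\cdot A(v')]/(2J)$.
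\end{proof}

\section{Conclusion}

The freedom to omit bidders does not make universal truthfulness free. For divisible service and polynomially bounded values, the best black-box loss with polynomially many queries lies between $\Omega((\log n/\log\log n)^{1/3})$ and $O(\log n)$, in both the worst-case and the Bayesian sense. The same instances admit a simple thinning mechanism, so there the averaging over coins is what makes thinning effective. The barrier concerns opaque allocation procedures. It does not apply to explicit click models such as that of~\cite{liu}, or to mechanisms that can test arbitrary service vectors for feasibility. We leave open the exact exponent of the logarithm and the worst-case loss for binary service.

\begin{thebibliography}{99}

\bibitem{blp} M. Babaioff, R. Lavi, and E. Pavlov. Single-value combinatorial auctions and algorithmic implementation in undominated strategies. \emph{Journal of the ACM} 56(1), 2009.

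\bibitem{balseiro} S. Balseiro, K. Bhawalkar, Y. Deng, Z. Feng, J. Mao, A. Mehta, V. Mirrokni, R. Paes Leme, D. Wang, and S. Zuo. Position auctions in AI-generated content. arXiv:2506.03309, 2025.

\bibitem{bh} X. Bei and Z. Huang. Bayesian incentive compatibility via fractional assignments. In \emph{SODA}, 2011.

\bibitem{cil} S. Chawla, N. Immorlica, and B. Lucier. On the impossibility of black-box transformations in mechanism design. arXiv:1109.2067; \emph{STOC}, 2012.

\bibitem{dd} S. Dobzinski and S. Dughmi. On the power of randomization in algorithmic mechanism design. \emph{SIAM Journal on Computing} 42(6), 2013.

\bibitem{dhkn} S. Dughmi, J. Hartline, R. Kleinberg, and R. Niazadeh. Bernoulli factories and black-box reductions in mechanism design. \emph{Journal of the ACM} 68(2), 2021.

\bibitem{dr} S. Dughmi and T. Roughgarden. Black-box randomized reductions in algorithmic mechanism design. \emph{SIAM Journal on Computing} 43(1), 2014.

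\bibitem{gs} D. Gamarnik and M. Sudan. Limits of local algorithms over sparse random graphs. \emph{Annals of Probability} 45(4), 2017.

\bibitem{glt} E. Gergatsouli, B. Lucier, and C. Tzamos. The complexity of black-box mechanism design with priors. In \emph{EC}, 2019.

\bibitem{hkm} J. Hartline, R. Kleinberg, and A. Malekian. Bayesian incentive compatibility via matchings. \emph{Games and Economic Behavior} 92, 2015.

\bibitem{hl} J. Hartline and B. Lucier. Bayesian algorithmic mechanism design. arXiv:0909.4756; \emph{STOC}, 2010.

\bibitem{hwz} Z. Huang, L. Wang, and Y. Zhou. Black-box reductions in mechanism design. In \emph{APPROX}, 2011.

\bibitem{jiang} T. Jiang, M. Gao, and S. Cai. A truthful-in-expectation 2-approximation for pair-specific cascade auctions in AI-generated content. arXiv:2610.34236, 2026.

\bibitem{johnson} S. Johnson. A new upper bound for error-correcting codes. \emph{IRE Transactions on Information Theory} 8(3), 1962.

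\bibitem{liu} J. Liu, Z. Liang, Z. Zhang, L. He, and F. Qian. Truthful by omission: Click thinning for LLM-native advertising. arXiv:2610.30999, 2026.

\bibitem{myerson} R. Myerson. Optimal auction design. \emph{Mathematics of Operations Research} 6(1), 1981.

\bibitem{ps} R. Pass and K. Seth. On the impossibility of black-box transformations in mechanism design. In \emph{SAGT}, 2014.

\bibitem{roughgarden} T. Roughgarden. Algorithmic game theory (Stanford CS364A), Lecture 4: Algorithmic mechanism design. Lecture notes, 2013.

\bibitem{suksompong} W. Suksompong. On black-box transformations in downward-closed environments. arXiv:1707.00230, 2017.

\end{thebibliography}

\end{document}
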